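\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{prop}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\Sym}{{\cal S}^{n\times n}}
\newcommand{\K}{{\cal K}}
\newcommand{\X}{{\cal X}}
\newcommand{\one}{{\bf 1}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}\ }
\newcommand{\epf}{\hfill$\Box$\medskip}
\begin{document}
\title{The fully nonlinear Yamabe problem without concavity
on locally conformally flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

On closed locally conformally flat manifolds, the problem of making a
symmetric function of the Schouten tensor constant by a conformal change
was solved by Schoen (\cite{S1} and \cite{S2}) for the trace, by Guan and
Wang (\cite{GW}) and Li and Li (\cite{LL1}) for the elementary symmetric
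functions, and by Li and Li (\cite{LL2}) for general concave functions.
Further existence theorems are due to Gursky and Viaclovsky (\cite{GV}),
Li and Nguyen (\cite{LN}), Chu, Li and Li (\cite{CLL}), and Ge, Wang and
Wei (\cite{GWW}), among others. These results rely on estimates of second
derivatives, which cannot be expected for general elliptic functions; see
Nadirashvili and Vl\u{a}du\c{t} (\cite{NV}). Question~1.1 in \cite{LL2}
asks whether a Lipschitz viscosity solution exists on locally conformally
flat manifolds when concavity is dropped. To our knowledge it has remained
open.

We show that the answer is yes. Smoothness and strict ellipticity of the
function, and convexity of its domain, can be dropped too.

Throughout, $(M,g)$ is a smooth closed connected Riemannian manifold of
dimension $n\ge3$,
\[
A_g=\frac1{n-2}\Big(Ric_g-\frac{R_g}{2(n-1)}g\Big)
\]
is its Schouten tensor, and $\lambda(A_g)$ is the vector of eigenvalues of
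$A_g$ with respect to $g$, in increasing order. We write
$\one=(1,\dots,1)$.

Let $\Gamma\subset\R^n$ be an open symmetric cone with
\begin{equation}
\Gamma+[0,\infty)^n\subset\Gamma\subset\{\lambda_1+\dots+\lambda_n>0\},
\label{G}
\end{equation}
and let $f\in C^0(\overline\Gamma)$ be such that
\begin{equation}
f\ \mbox{is symmetric and nondecreasing in each variable},
\label{f1}
\end{equation}
\begin{equation}
f=0\ \ \mbox{on}\ \partial\Gamma,\qquad
\lim_{s\to\infty}f(s\lambda)=\infty\quad\forall\,\lambda\in\Gamma.
\label{f2}
\end{equation}
The equation for a conformal metric $\hat g=e^{2\phi}g$ is
\begin{equation}
f(\lambda(A_{\hat g}))=1,\quad\lambda(A_{\hat g})\in\Gamma\qquad
\mbox{on}\ M.
\label{eqf}
\end{equation}
We use viscosity solutions as in \cite{Li}. Let $\phi$ be continuous. A
$C^2$ conformal metric $h$, defined near $x$, {\it touches $\hat g$ from
below} at $x$ if $h\le\hat g$ with equality at $x$. Touching from above is
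defined likewise. Then (\ref{eqf}) means that $\lambda(A_h)(x)$ belongs to
$\{\lambda\in\Gamma\,|\,f\ge1\}$ whenever $h$ touches from below, and does
not belong to $\{\lambda\in\Gamma\,|\,f>1\}$ whenever $h$ touches from
above.

\begin{thm}
Let $(f,\Gamma)$ satisfy (\ref{G}), (\ref{f1}) and (\ref{f2}). Suppose
that $(M,g)$ is locally conformally flat and that $\lambda(A_g)\in\Gamma$
on $M$. Then (\ref{eqf}) has a viscosity solution $\hat g=e^{2\phi}g$,
where $\phi$ is Lipschitz and
\begin{equation}
|\nabla\phi|_g\le C\quad\mbox{a.e. on}\ M,\qquad
\mbox{with $C$ depending only on $(M,g)$}.
\label{lip}
\end{equation}
\label{thm1}
\end{thm}

\begin{rem}
The hypotheses of question~1.1 in \cite{LL2} imply
(\ref{G})--(\ref{f2}), and $u=e^{\frac{n-2}2\phi}$ is the positive
Lipschitz function asked for there.
\end{rem}

Theorem~\ref{thm1} follows from a necessary and sufficient condition for
solvability. Call $(M,g)$ {\it Kleinian} if it is conformally
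diffeomorphic to $\Omega/G$, where $\Omega\subset\Sn$ is open and
connected and $G$ is a group of M\"obius transformations acting freely and
properly discontinuously on $\Omega$. By a theorem of Schoen and Yau
(\cite{SY}), every closed locally conformally flat manifold of positive
scalar curvature is Kleinian. Let $V\subset\R^n$ be a nonempty closed
symmetric set with
\begin{equation}
V+[0,\infty)^n\subset V,\qquad 0\notin V,
\label{V}
\end{equation}
and consider
\begin{equation}
\lambda(A_{\hat g})\in\partial V\qquad\mbox{on}\ M.
\label{eqV}
\end{equation}
A continuous conformal metric is a {\it supersolution} of (\ref{eqV}) if
$\lambda(A_h)(x)\in V$ whenever $h$ touches it from below at $x$. It is a
{\it subsolution} if $\lambda(A_h)(x)\notin{\rm int}\,V$ whenever $h$
touches it from above at $x$, and a viscosity solution if it is both.

\begin{thm}
Let $(M,g)$ be Kleinian and let $V$ be as above. Then (\ref{eqV}) has a
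viscosity solution if and only if it has a supersolution. In that case it
has a Lipschitz viscosity solution satisfying (\ref{lip}).
\label{thm2}
\end{thm}

If the volume is prescribed instead of the value of the constant, no
curvature hypothesis is needed.

\begin{thm}
Let $(M,g)$ be Kleinian, let $f\in C^0(\R^n)$ satisfy (\ref{f1}), and let
$v>0$. Then there is a Lipschitz metric $\hat g=e^{2\phi}g$ of volume $v$,
satisfying (\ref{lip}), for which $f(\lambda(A_{\hat g}))$ is constant in
the viscosity sense.
\label{thm3}
\end{thm}

\begin{rem}
The eigenvalues of the Ricci tensor are $(n-2)\lambda_i+\sum_l\lambda_l$.
So for each $1\le j\le n$ a Kleinian manifold carries a conformal metric
whose $j$-th Ricci eigenvalue is constant. For $1<j<n$ this equation is
neither concave nor convex. The case $j=1$ was studied, on general
manifolds, by Guan and Wang in \cite{GW2}.
\end{rem}

\begin{rem}
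In the generality of Theorem~\ref{thm2}, estimate (\ref{lip}) does not
hold for all viscosity solutions, even if $M$ is not the sphere. Let $V$
consist of the vectors having at least $n-1$ entries $\ge\frac12$. Put
$w_b=(b^{-1}+b|x|^2)/2$, so that $w_b^{-2}|dx|^2$ is round with
$\lambda=\frac12\one$, and let $w=\min\{w_1,w_b\}$ with $b>1$. Clearly
$w^{-2}|dx|^2$ is a subsolution of (\ref{eqV}), and it is a solution away
from the sphere $\Sigma=\{|x|^2=1/b\}$.

Suppose that a $C^2$ function $\xi\ge w$ equals $w$ at $x\in\Sigma$. Then
$\nabla\xi(x)=\nabla\tilde w(x)$ for some convex combination
$\tilde w=(\alpha+\beta|x|^2)/2$ of $w_1$ and $w_b$, and
$\nabla^2(\xi-\tilde w)\ge0$ on $T_x\Sigma$. The eigenvalues of
$\tilde w^{-2}|dx|^2$ all equal $\alpha\beta/2\ge\frac12$, so those of
$\xi^{-2}|dx|^2$ at $x$ lie in $V$. Thus $w^{-2}|dx|^2$ is a solution. It
differs from the round metric only inside $\Sigma$, and letting
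$b\to\infty$ gives an unbounded family of solutions on $\R P^n$.
\label{rem3}
\end{rem}

Following the Liouville theorem of Li and Li in \cite{LL}, we use
the method of moving spheres, which needs only ellipticity and conformal
invariance. In both settings there are singular points of the larger of the two
functions being compared. In \cite{LL} there is one such point, and it is
controlled by superharmonicity. Here there is a whole limit set, and it is
controlled by the compactness of $M$.

By Remark~\ref{rem3} we cannot use the method to estimate an arbitrary
solution. We use it to define a class of metrics, those for which the
spheres do not stop before reaching $\partial\Omega$. This class is convex,
and compact up to scaling. We construct a map which preserves it and whose
fixed points are solutions, and apply Schauder's theorem. The map is an
implicit time step of a curvature flow. That flows preserve reflection
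inequalities was used by Ye (\cite{Y}) and by Chow and Gulliver
(\cite{CG}), and reflection in the developing image goes back to Schoen
(\cite{S2}).

\bigskip

Let $\Sym$ denote the real symmetric $n\times n$ matrices. For a $C^2$
function $\phi$ on an open subset of $\R^n$, and $w=e^{-\phi}$, the
Schouten eigenvalues of $e^{2\phi}|dx|^2$ are the eigenvalues of
\begin{equation}
A[\phi]:=e^{-2\phi}\Big(-\nabla^2\phi+\nabla\phi\otimes\nabla\phi
-\frac12|\nabla\phi|^2I\Big)=w\nabla^2w-\frac12|\nabla w|^2I.
\label{A}
\end{equation}
For a M\"obius transformation $\gamma$ with conformal factor $|\gamma'|$,
set
\[
\phi_\gamma:=\phi\circ\gamma+\log|\gamma'|.
\]
Then $A[\phi_\gamma](x)$ is orthogonally conjugate to $A[\phi](\gamma x)$.

Fix a continuous function $F:\Sym\to[-1,1]$ which is invariant under
orthogonal conjugation and satisfies $F(A)\le F(A')$ for $A\le A'$. Adding
a constant to $\phi$ multiplies $A[\phi]$ by a positive number, and we
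have no information on how $F$ changes under such a multiplication. To
obtain a comparison principle in spite of this, we borrow the form of
Godunov's numerical flux and define
\[
E(A,t):=\left\{
\begin{array}{ll}
t+\max\limits_{|s|\le5t}F(e^sA+tI),& t\ge0,\\[3mm]
t+\min\limits_{|s|\le5|t|}F(e^sA+tI),& t\le0.
\end{array}\right.
\]
The function $E$ is continuous, invariant under orthogonal conjugation and
nondecreasing in $A$. Moreover
\begin{equation}
E(A,0)=F(A),\qquad |E(A,t)-t|\le1.
\label{E}
\end{equation}

Given a continuous function $\psi$ and a number $\kappa$, consider the
equation
\begin{equation}
E(A[\phi],\phi-\psi)=\kappa.
\label{step}
\end{equation}
A locally bounded upper semicontinuous function $\phi$ is a subsolution of
(\ref{step}) if $E(A[\xi](x),\phi(x)-\psi(x))\le\kappa$ whenever a $C^2$
function $\xi$ touches $\phi$ from above at $x$. Lower semicontinuous
supersolutions are defined symmetrically. If $\phi$ is a subsolution
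(supersolution) with data $(\psi,\kappa)$, then $\phi_\gamma$ is a
subsolution (supersolution) with data $(\psi_\gamma,\kappa)$.

\begin{lem}
Let $t_1>t_2$, $|\sigma|\le5(t_1-t_2)$ and
$0\le\epsilon\le e^{-5|t_2|}(t_1-t_2)$. If $A_1,A_2\in\Sym$ satisfy
$A_2\le e^\sigma A_1+\epsilon I$, then
\[
E(A_1,t_1)-E(A_2,t_2)\ge t_1-t_2.
\]
\label{lem1}
\end{lem}
\pf{Lemma~\ref{lem1}} If $|s_2|\le5|t_2|$ and $s_1=s_2+\sigma$, then
$e^{s_2}A_2+t_2I\le e^{s_1}A_1+t_1I$. It therefore suffices to find such a
pair with
\[
E(A_2,t_2)-t_2\le F(e^{s_2}A_2+t_2I),\qquad
F(e^{s_1}A_1+t_1I)\le E(A_1,t_1)-t_1.
\]
If $t_2\ge0$, let $s_2$ attain the maximum defining $E(A_2,t_2)$; then
$|s_1|\le5t_1$. If $t_1\le0$, let $s_1$ attain the minimum defining
$E(A_1,t_1)$; then $|s_2|\le5|t_2|$. If $t_2<0<t_1$, take
$s_i=\sigma t_i/(t_1-t_2)$; then $|s_i|\le5|t_i|$ for $i=1,2$. In each
case both inequalities hold.
\epf

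\begin{lem}
On an open subset of $\R^n$, let $\phi_1$ be a subsolution of (\ref{step})
with data $(\psi_1,\kappa_1)$, and let $\phi_2$ be a supersolution with
data $(\psi_2,\kappa_2)$. If $\phi_1-\phi_2$ has a local maximum at $x_0$,
with value $\delta>0$, then
\begin{equation}
\delta\le2\max\{\psi_1(x_0)-\psi_2(x_0),\ \kappa_1-\kappa_2\}.
\label{cmp}
\end{equation}
\label{lem2}
\end{lem}

\begin{rem}
Localizing the maximum produces an error proportional to a gradient on
which we have no bound. We absorb it in the quadratic term of (\ref{A}).
Perturbations for this purpose were used by Li, Nguyen and Wang in
\cite{LNW}.
\end{rem}

\pf{Lemma~\ref{lem2}} Let $x_0=0$ and suppose that (\ref{cmp}) fails. Put
$w_i=e^{-\phi_i}$, so that $w_1$ is lower and $w_2$ is upper
semicontinuous. On a small closed ball $\overline B$ centered at $0$, both
functions lie between positive constants, and $w_2\le e^\delta w_1$ with
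equality at $0$. Below, $\eta>0$ is small and $C$ denotes constants
independent of $\eta$.

Set $\theta=(1+\eta)e^\delta$, and let $(x_j,y_j)$ be a maximum point on
$\overline B\times\overline B$ of
\[
\Phi_j(x,y)=w_2(y)-|y|^4-\theta w_1(x)-\frac j2|x-y|^2.
\]
Along a subsequence, $x_j$ and $y_j$ converge to the same point $z$.
Semicontinuity and the inequality $\Phi_j(x_j,y_j)\ge\Phi_j(z,z)$ imply
$w_1(x_j)\to w_1(z)$ and $w_2(y_j)\to w_2(z)$. Using
$w_2\le e^\delta w_1$ and $\Phi_j(x_j,y_j)\ge\Phi_j(0,0)$, we get
\[
\eta e^\delta w_1(z)\le\theta w_1(z)-w_2(z)\le\eta e^\delta w_1(0)-|z|^4.
\]
Hence we can fix $j=j(\eta)$ so large that $x=x_j$, $y=y_j$,
$a=\theta w_1(x)$ and $b=w_2(y)$ satisfy
\begin{equation}
|x|^4+|y|^4\le C\eta,\qquad \eta/C\le a-b\le C\eta.
\label{ab}
\end{equation}
In particular $x$ and $y$ are interior points of $\overline B$.

By the theorem on sums (theorem~3.2 in \cite{CIL}), there are $p\in\R^n$
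and symmetric matrices $Y\le X$ such that $(p,X)$ is in the closed second
order subjet of $\theta w_1$ at $x$, and $(p,Y)$ is in the closed second
order superjet of $w_2-|\cdot|^4$ at $y$. Let $q$ and $Z$ be the gradient
and the Hessian of $|\cdot|^4$ at $y$, so that $|q|^2\le C\eta^{3/2}$ and
$Z\le C\eta^{1/2}I$. Put
\[
A_1=\theta^{-2}\Big(aX-\frac12|p|^2I\Big),\qquad
A_2=b(Y+Z)-\frac12|p+q|^2I,
\]
\[
t_1=\phi_1(x)-\psi_1(x),\qquad t_2=\phi_2(y)-\psi_2(y).
\]
Touching $w_i$ from one side is the same as touching $\phi_i$ from the
other. So, by (\ref{A}) and the continuity of $E$, $\psi_1$ and $\psi_2$,
\begin{equation}
E(A_1,t_1)\le\kappa_1,\qquad E(A_2,t_2)\ge\kappa_2.
\label{two}
\end{equation}

Since $b<a$, maximizing in $p$ gives
$\frac ba|p|^2-|p+q|^2\le\frac b{a-b}|q|^2$. Define $\sigma$ by
$e^\sigma=\theta^2b/a$. Then, by (\ref{ab}),
\[
A_2-e^\sigma A_1\le bZ+\frac{b|q|^2}{2(a-b)}I\le C\eta^{1/2}I.
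\]
As $\eta\to0$, we have $\sigma\to2\delta$ and
$\phi_1(x)-\phi_2(y)=\log(\theta b/a)\to\delta$. Thus
\[
t_1-t_2\to\delta-\psi_1(0)+\psi_2(0)>\frac\delta2,
\]
while $t_2$ stays bounded. For small $\eta$, Lemma~\ref{lem1} applies, and
with (\ref{two}) it gives $\kappa_1-\kappa_2\ge t_1-t_2>\delta/2$. This
contradicts the failure of (\ref{cmp}).
\epf

From here to the end of the proof of Proposition~\ref{prop2}, $M=\Omega/G$
is Kleinian and $\Lambda:=\Sn\setminus\Omega$ has at least two points. We
identify $\Sn$ with $\R^n\cup\{\infty\}$ in such a way that
$\infty\in\Lambda$. The continuous conformal metrics on $M$ lift to the
metrics $e^{2\phi}|dx|^2$ with $\phi$ in
\[
\X:=\{\phi\in C^0(\Omega)\ |\ \phi_\gamma=\phi\ \ \forall\,\gamma\in G\}.
\]
The difference of two elements of $\X$ is a continuous function on $M$.
So $\X$ is an affine space over $C^0(M)$, and we give it the uniform
topology. Let $\phi_g\in\X$ correspond to $g$.

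For a ball $B=B_r(x)$, let
\[
\iota_B(y)=x+\frac{r^2(y-x)}{|y-x|^2},\qquad
\phi^B(y):=\phi_{\iota_B}(y)=\phi(\iota_By)+2\log\frac r{|y-x|}.
\]
Fix a point $o\in\Omega$, and define
\begin{eqnarray*}
\K&:=&\{\phi\in\X\ |\ \phi^B\le\phi\ \mbox{on}\ \Omega\setminus B\
\mbox{for every ball $B$ with}\ \overline B\subset\Omega\},\\
\K_0&:=&\{\phi\in\K\ |\ \phi(o)=0\}.
\end{eqnarray*}
The set $\K$ is invariant under the addition of constants.

To produce an element of $\K$ we use the metric introduced by Ferrand in
\cite{Fe}. For an open set $D\subset\Sn$ whose complement has at least two
points, let
\[
\rho_D(y):=\max_{a,b\in\Sn\setminus D}\frac{|a-b|}{|y-a||y-b|},\qquad
y\in D\cap\R^n.
\]
The quotient is read as $1/|y-a|$ if $b=\infty\ne a$, and as $0$ if $a=b$.
It is continuous in $(y,a,b)$, so $\rho_D$ is continuous and positive.
Also $\rho_D(y)\to\infty$ as $y$ tends to a point of $\R^n\setminus D$.
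The identity $|\gamma a-\gamma b|^2=|\gamma'(a)||\gamma'(b)||a-b|^2$ gives
\begin{equation}
(\log\rho_D)_\gamma=\log\rho_{\gamma^{-1}D}
\label{fer}
\end{equation}
for every M\"obius transformation $\gamma$.

\begin{lem}
The function $\log\rho_\Omega$ belongs to $\K$. Every $\phi\in\K$ is
locally Lipschitz, with
\begin{equation}
|\nabla\phi(y)|\le\frac3{d(y)}\quad\mbox{a.e.},\qquad
d(y):={\rm dist}(y,\R^n\setminus\Omega).
\label{grad}
\end{equation}
The set $\K_0$ is a nonempty compact convex subset of $\X$.
\label{lem3}
\end{lem}
\pf{Lemma~\ref{lem3}} By (\ref{fer}), $\log\rho_\Omega\in\X$. Let
$B=B_r(x)$ with $\overline B\subset\Omega$, and let
$y\in\Omega\setminus B$. For $a\in\Lambda\cap\R^n$,
\[
\frac{|y-x|^2}{r^2}|\iota_By-a|^2-|y-a|^2
=\frac{(|y-x|^2-r^2)(|a-x|^2-r^2)}{r^2}\ge0.
\]
Hence
\[
\frac r{|y-x|}\cdot\frac1{|\iota_By-a|}\le\frac1{|y-a|}.
\]
Multiply this by the same inequality for $b\in\Lambda$, or by
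$r/|y-x|\le1$ if $b=\infty$. Taking the maximum in the definition of
$\rho_\Omega$, we find $(\log\rho_\Omega)^B(y)\le\log\rho_\Omega(y)$.

The gradient bound is a form of the calculus lemma in \cite{LL2}. Let
$\phi\in\K$, $y\in\Omega$, $s=d(y)/3$, and $z=y+he$ with $|e|=1$ and
$0<h<s$. The ball $B$ with center $y-se$ and radius $\sqrt{s(s+h)}$ has
its closure in $\Omega$. We have $z\in\Omega\setminus B$ and
$\iota_Bz=y$, so the inequality $\phi^B(z)\le\phi(z)$ gives
\[
\phi(y)-\phi(z)\le\log\frac{s+h}s\le\frac{3|y-z|}{d(y)}.
\]
Exchanging $y$ and $z$, we obtain (\ref{grad}).

The conditions defining $\K_0$ are closed and convex, since
$\phi^B-\phi$ is affine in $\phi$. As $\Omega$ is connected, (\ref{grad})
shows that $\K_0$ is bounded and equicontinuous on compact subsets of
$\Omega$. One such subset projects onto $M$, so $\K_0$ is compact by the
Arzel\`a--Ascoli theorem.
\epf

\begin{lem}
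For $\psi\in\X$ and $\kappa\in\R$, equation (\ref{step}) has exactly one
viscosity solution $\phi=T_\kappa\psi$ in $\X$. It depends continuously on
$(\psi,\kappa)$, and
\begin{equation}
|T_\kappa\psi-\psi-\kappa|\le1.
\label{T}
\end{equation}
\label{lem4}
\end{lem}
\pf{Lemma~\ref{lem4}} We use Perron's method in the form given by Ishii
(\cite{I}). Let ${\cal P}$ be the family of all subsolutions $\zeta$ on
$\Omega$ with $|\zeta-\psi-\kappa|\le1$. By (\ref{E}) it contains
$\psi+\kappa-1$. Let $\phi$ be its pointwise supremum. The upper
semicontinuous envelope of a locally bounded supremum of subsolutions is a
subsolution (lemma~4.2 in \cite{CIL}, whose proof needs only the
continuity of the operator). Hence $\phi$ equals this envelope, and
$\phi\in{\cal P}$.

We claim that the lower semicontinuous envelope $\phi_*$ is a
supersolution. Otherwise some $C^2$ function $\xi$ touches $\phi_*$ from
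below at a point $x_0$ where $E(A[\xi],\xi-\psi)<\kappa$. By (\ref{E}),
$\xi(x_0)<\psi(x_0)+\kappa+1$. For small $r$, the function
$\zeta=\xi+r^4/2-|x-x_0|^4$ is a subsolution in $B_r(x_0)$ and is less
than $\psi+\kappa+1$ there. It is less than $\phi$ near
$\partial B_r(x_0)$. Replacing $\phi$ by $\max\{\phi,\zeta\}$ in this ball
gives a member of ${\cal P}$. Since $\zeta(x_0)>\phi_*(x_0)$, this member
exceeds $\phi$ somewhere, a contradiction.

The family ${\cal P}$ is preserved by $\zeta\mapsto\zeta_\gamma$ for
$\gamma\in G$, so $\phi_\gamma=\phi$. Thus $\phi-\phi_*$ descends to an
upper semicontinuous function on $M$, and it attains its maximum. By
Lemma~\ref{lem2} this maximum is not positive. Therefore $\phi=\phi_*$ is
a solution in $\X$, and it satisfies (\ref{T}).

If $\phi_1,\phi_2\in\X$ are solutions with data $(\psi_i,\kappa_i)$, then
$\phi_1-\phi_2$ attains its maximum and its minimum, and Lemma~\ref{lem2}
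gives
\[
\|\phi_1-\phi_2\|_{\infty}\le
2\max\{\|\psi_1-\psi_2\|_\infty,\ |\kappa_1-\kappa_2|\}.
\]
This proves uniqueness and continuity.
\epf

\begin{prop}
For every $\kappa\in\R$, $T_\kappa$ maps $\K$ into $\K$.
\label{prop1}
\end{prop}
\pf{Proposition~\ref{prop1}} Let $\psi\in\K$ and $\phi=T_\kappa\psi$, and
let $B$ be a ball with $\overline B\subset\Omega$. The set
$\Lambda'=\iota_B(\Lambda)$ is a compact subset of $B$, and $\iota_B$
exchanges $\Omega\setminus B$ and $\overline B\setminus\Lambda'$. Pulling
back by $\iota_B$, we see that
\begin{equation}
\psi\le\psi^B\quad\mbox{on}\ \overline B\setminus\Lambda',
\label{in}
\end{equation}
and that we must prove the same inequality for $\phi$.

The function $\phi-\phi^B$ is continuous on
$\overline B\setminus\Lambda'$ and vanishes on $\partial B$. Since $M$ is
compact, $\phi\ge\log\rho_\Omega-C$ for some constant $C$. By (\ref{fer}),
\[
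\phi^B(y)\ge\log\rho_{\iota_B(\Omega)}(y)-C\to\infty
\qquad\mbox{as}\ y\to\Lambda',
\]
whereas $\phi$ is bounded on $\overline B$. So if $\phi-\phi^B$ is
positive somewhere, it has a positive maximum $\delta$ at a point $x_0$ of
the open set $B\setminus\Lambda'$. On this set $\phi$ and $\phi^B$ solve
(\ref{step}) with data $(\psi,\kappa)$ and $(\psi^B,\kappa)$ respectively.
Lemma~\ref{lem2} and (\ref{in}) give
\[
\delta\le2\max\{\psi(x_0)-\psi^B(x_0),0\}=0,
\]
a contradiction.
\epf

The set $\K$ is not compact in the direction of the constants. The next
proposition treats that direction by a sign condition.

\begin{prop}
Let $\kappa:[s_0,s_1]\to\R$ and $m:\K_0\times[s_0,s_1]\to\R$ be
continuous, and put $\psi_{\chi,s}=\chi+m(\chi,s)$. Suppose that, whenever
$T_{\kappa(s)}\psi_{\chi,s}-\psi_{\chi,s}$ is a constant $c$,
\begin{equation}
c\le0\quad\mbox{if}\ s=s_0,\qquad c\ge0\quad\mbox{if}\ s=s_1.
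\label{sign}
\end{equation}
Then for some $(\chi,s)$ the function $\psi=\psi_{\chi,s}$ is a viscosity
solution of $F(A[\psi])=\kappa(s)$ in $\Omega$.
\label{prop2}
\end{prop}
\pf{Proposition~\ref{prop2}} Write
$\phi_{\chi,s}=T_{\kappa(s)}\psi_{\chi,s}$ and
$c(\chi,s)=(\phi_{\chi,s}-\psi_{\chi,s})(o)$. Let $\Pi$ be the nearest
point projection of $\R$ onto $[s_0,s_1]$. By Lemma~\ref{lem4} and
Proposition~\ref{prop1},
\[
(\chi,s)\longmapsto
\Big(\phi_{\chi,s}-\phi_{\chi,s}(o),\ \Pi\big(s-c(\chi,s)\big)\Big)
\]
is a continuous map of $\K_0\times[s_0,s_1]$ into itself. By
Lemma~\ref{lem3} and Schauder's theorem it has a fixed point $(\chi,s)$.

At this point $\phi_{\chi,s}-\psi_{\chi,s}$ is the constant
$c=c(\chi,s)$, and $s=\Pi(s-c)$. If $c>0$ then $s=s_0$, and if $c<0$ then
$s=s_1$. Both are excluded by (\ref{sign}). Hence
$\phi_{\chi,s}=\psi_{\chi,s}$, and the conclusion follows from
$E(A,0)=F(A)$.
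\epf

Before proving the theorems we make two observations. First, applying
(\ref{grad}) on a compact subset of $\Omega$ which projects onto $M$, we
see that $\phi-\phi_g$ satisfies (\ref{lip}) for every $\phi\in\K$. The
constant depends only on $(M,g)$, because the definition of $\K$ does not
involve any equation.

Second, suppose that $\Lambda$ has fewer than two points. If it is empty,
then $G$ is finite, so it fixes a point of hyperbolic $(n+1)$-space and
preserves a round metric. If $\Lambda=\{\infty\}$, then $G$ is a group of
similarities acting freely on $\R^n$, hence a group of isometries. In
these two cases $g$ is conformal to a smooth metric $g_0$ with
$\lambda(A_{g_0})=\frac12\one$ or $\lambda(A_{g_0})=0$ respectively. All
constant multiples of $g_0$ satisfy (\ref{lip}) with the same constant.

\pf{Theorem~\ref{thm3}} If $\Lambda$ has fewer than two points, take the
multiple of $g_0$ which has volume $v$.

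Otherwise let $F(A)=\tanh f(\lambda(A))$. This function is nondecreasing,
because the ordered eigenvalues $\lambda(A)$ are nondecreasing in $A$.
Take $[s_0,s_1]=[-1,1]$ and $\kappa(s)=s$. Let $m(\chi,s)$ be the constant
for which the metric on $M$ defined by $\chi+m$ has volume $v$. By
(\ref{T}) we have $|c-s|\le1$, so (\ref{sign}) holds.
Proposition~\ref{prop2} gives $\psi\in\K$, of volume $v$, with
$F(A[\psi])=\kappa$ for some constant $\kappa$.

Suitable constant multiples of $g$ touch this metric from above and from
below. Thus $\kappa$ lies between two values of $F$, and $|\kappa|<1$. The
metric therefore solves $f(\lambda(A_{\hat g}))=\tanh^{-1}\kappa$.
\epf

\pf{Theorem~\ref{thm2}} Every solution is a supersolution. For the
converse, let
\[
d_V(\lambda):=\max\{t\in\R\ |\ \lambda-t\one\in V\}.
\]
Since $V$ is nonempty and closed and satisfies (\ref{V}), $d_V$ is finite.
It is symmetric and nondecreasing in each variable, and
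$d_V(\lambda+t\one)=d_V(\lambda)+t$. Hence it is continuous, and
\[
V=\{d_V\ge0\},\qquad{\rm int}\,V=\{d_V>0\},\qquad d_V(0)<0.
\]
With $F(A)=\tanh d_V(\lambda(A))$, equation (\ref{eqV}) becomes
$F(A[\phi])=0$, with the same subsolutions and supersolutions.

If $\Lambda$ is empty, the multiple of $g_0$ with eigenvalues
$-d_V(0)\one$ is a solution. If $\Lambda$ is one point there is no
supersolution, since a multiple of the flat metric $g_0$ would touch it
from below and $0\notin V$.

Now let $\Lambda$ have at least two points, and let $\bar\phi\in\X$ be a
supersolution. We apply Proposition~\ref{prop2} with $\kappa\equiv0$,
$s_0=0$, $s_1$ large, and
\[
m(\chi,s)=s-\max_\Omega(\chi-\bar\phi).
\]
To check (\ref{sign}), let $\psi=\psi_{\chi,s}$ and suppose that
$T_0\psi=\psi+c$ with $c$ constant. By (\ref{T}), $|c|\le1$.

Suppose that $s=0$ and $c>0$. Then $\max(\psi-\bar\phi)=0$, so
$T_0\psi-\bar\phi$ has the positive maximum $c$ at a point where
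$\psi=\bar\phi$. Since $E(A,0)=F(A)$, the function $\bar\phi$ is a
supersolution of (\ref{step}) with data $(\bar\phi,0)$. Lemma~\ref{lem2}
gives $c\le0$, a contradiction.

Suppose that $s=s_1$ and $c<0$. Let $\mu=\min(T_0\psi-\phi_g)$. As $\K_0$
is compact, $\mu\ge s_1-C_1$ with $C_1$ independent of $\chi$ and $s_1$.
The function $\phi_g+\mu$ touches $T_0\psi$ from below at some point $x$.
With $A=e^{-2\mu}A[\phi_g](x)$, we get
\[
0\le E(A,c)\le c+F(A+cI)<F(A).
\]
But the eigenvalues of $A[\phi_g]$ are bounded on $\Omega$, and $F(0)<0$.
So $F(A)<0$ if $s_1$ has been chosen large enough, again a contradiction.

Thus (\ref{sign}) holds, and Proposition~\ref{prop2} gives a solution in
$\K$.
\epf

\pf{Theorem~\ref{thm1}} By (\ref{G}) the scalar curvature of $g$ is
positive, so $(M,g)$ is Kleinian by the theorem of Schoen and Yau. Let
\[
V=\{\lambda\in\overline\Gamma\ |\ f(\lambda)\ge1\}.
\]
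This set is closed and symmetric. By (\ref{f2}) it is nonempty and
contained in $\Gamma$, and by (\ref{G}) and (\ref{f1}) it satisfies
(\ref{V}).

Given $x\in M$, choose $\epsilon>0$ such that
$\lambda^x:=\lambda(A_g)(x)-\epsilon\one\in\Gamma$. Near $x$ we have
$\lambda(A_g)\ge\lambda^x$ componentwise, and $s\lambda^x\in V$ for all
large $s$ by (\ref{f2}). Since $M$ is compact, there is an $s>0$ with
\[
\lambda(A_{g/s})=s\lambda(A_g)\in V\qquad\mbox{on}\ M.
\]
So $g/s$ is a supersolution of (\ref{eqV}), and Theorem~\ref{thm2} gives a
solution of (\ref{eqV}) satisfying (\ref{lip}). Because
$V=\{\lambda\in\Gamma\,|\,f\ge1\}$ and
$\{\lambda\in\Gamma\,|\,f>1\}\subset{\rm int}\,V$, it is a viscosity
solution of (\ref{eqf}).
\epf

\end{document}
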